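\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[square,authoryear]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Cb}{C^\infty_b}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[2]{\left\langle #1,#2\right\rangle}

\begin{document}

\title{The Flexibility of Hamiltonian Flows in Infinite Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that, on an infinite dimensional Hilbert space with its
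strong symplectic form, the flow of every smooth vector field with bounded
support and bounded derivatives is a uniform limit of Hamiltonian flows.
The Hamiltonians have bounded derivatives of all orders and can be taken
uniformly small. In particular, a Hamiltonian flow can carry a ball into an
arbitrarily small ball, so Gromov's nonsqueezing theorem is false in
infinite dimensions. The proof combines a Lie-Poisson reduction, in which a
field is described by its Lagrangian mass label, with an explicit case of
Kuiper's theorem. The same construction exhibits the Euler equations with a
non-Hamiltonian, circulation preserving feedback as a limit of Hamiltonian
systems.
\end{abstract}

\tableofcontents

\section{Introduction}
Knowing that a mechanical system is Hamiltonian tells us a great deal
before a single trajectory has been computed. With finitely many degrees of
freedom the flow preserves volume, so it cannot carry a ball into a smaller
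ball. By \cite{Gromov1985} it cannot even carry a ball into a thinner
symplectic cylinder. By the Eliashberg-Gromov theorem, such flows cannot
converge uniformly to a flow with friction. The hope of having similar
information about fluids and fields is one of the main reasons for putting
their equations in Hamiltonian form.

For a PDE, it takes work just to say what this form is, because the
symplectic structure is often weak and the vector field is unbounded. A
general framework was set up by \cite{ChMa1974}. For an ideal fluid,
\cite{VaMa2005}, building on \cite{Arnold1966} and \cite{EbMa1970}, proved
that the time $t$ maps are Poisson by carrying out a nonsmooth reduction
between the Lagrangian and Eulerian representations. Our starting point is
the question that comes next. Once a flow with infinitely many degrees of
freedom is known to be canonical, what is it forbidden to do?
\medskip

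There is no Liouville measure on a Hilbert space, but Gromov's theorem has
a statement that does not mention the dimension, and it has served as the
test case. \cite{Kuksin1995} proved nonsqueezing for Hamiltonian PDEs whose
flows are compact perturbations of linear ones. \cite{Bourgain1994},
\cite{CKSTT2005} and \cite{KiViZh2021}, among others, proved it for
particular Schr\"odinger and KdV equations by finite dimensional
approximation. For general symplectic maps of a Hilbert space with bounded
derivatives, \cite{AbMa2015} proved it when the image of the ball is
convex, and \cite{SuTu2016} proved it under additional bounds in a Hilbert
scale. Whether it holds without such hypotheses is a long-standing
question, discussed in \cite{AbMa2015}. To our knowledge it has remained
open.

{\it The purpose of this paper is to answer this question in the negative,
and to show more generally that in infinite dimensions Hamiltonian flows
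cannot be told apart from arbitrary flows in the uniform norm.} Given a
time dependent vector field with bounded support and bounded derivatives,
and given $\eps>0$, we construct a Hamiltonian $H$ with $|H|\le\eps$ whose
flow stays within $\eps$ of the given flow for {\it all} initial conditions
and all $t\in[0,1]$ (Theorem \ref{t:main}). The usual analytical
difficulties play no part in this: the symplectic form is strong, and all
derivatives of $H$ are bounded. It follows that any ball can be moved into
any smaller ball, that no symplectic capacity is defined on all bounded
open sets, and that the unit ball is symplectomorphic to the whole space.
Nonsqueezing fails even for time independent polynomial Hamiltonians.

Several of the ingredients have earlier sources. The relation between loops
of Hamiltonian maps and squeezing goes back to \cite{LaMc1995}, and
\cite{ElKiPo2006} used positive contractible loops to squeeze contact
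domains. Our loops come from the theorem of \cite{Kuiper1965}. We contract
them by absorption arguments of the kind found there and in
\cite{DiDo1963}, written in terms of the isometries of \cite{Cuntz1977}.
Passing from a group to a group of functions on an interval, in order to
make a contraction cheap, is the idea of \cite{HaMy1958}. The force that we
produce is a geometric phase in the sense of \cite{Berry1984}. A
topological precedent for the conclusion is the Lipschitz contractibility
of infinite dimensional spheres (see \cite{BeSt1983}).
\medskip

The paper is arranged as follows. Notation is fixed in \S\ref{s:flows}, and
the mechanism is described informally in \S\ref{s:motivation}. In
\S\ref{s:reservoir} we build a Hamiltonian system, the reservoir, that
exerts a prescribed force no matter what state it is in. In
\S\ref{s:geometry} we use it to prove the approximation theorem, its
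consequences, and a version for ideal fluids. Some remaining questions are
collected in \S\ref{s:conclusions}.

\section{Hamiltonian Flows on a Hilbert Space}\label{s:flows}
All Hilbert spaces in this paper are separable. Hermitian products
$\scal{\cdot}{\cdot}$ are linear in the second argument, and
$(u,v)=\operatorname{Re}\scal{u}{v}$. Derivatives and polynomials are
understood over $\R$, and gradients are taken with respect to
$(\cdot,\cdot)$. We write $\Cb$ for the class of smooth maps that are
bounded and have bounded Fr\'echet derivatives of every order.

Let $\HH$ be an infinite dimensional complex Hilbert space. Its symplectic
form, Hamiltonian vector fields and Poisson bracket are
\[
\Omega(u,v)=(u,iv),\qquad X_H=i\nabla H,\qquad
\{F,H\}=dF(X_H)=(\nabla F,i\nabla H).
\]
Every constant strong symplectic form on a real Hilbert space has this form
for an equivalent norm. We denote by $B_R$ the open ball of radius $R$
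about the origin. For a fixed unit vector $e$, the symplectic cylinder of
radius $r$ is
\[
\mathrm{Cyl}_r=\{z\in\HH : |\scal{e}{z}|<r\}.
\]

The following is standard ODE theory; see \cite{ChMa1974} for the
symplectic assertions.

\begin{proposition}
If $H\in\Cb([0,1]\times\HH,\R)$, then $X_H$ has a flow $\phi_t$, $0\le t\le
1$, defined on all of $\HH$. Each $\phi_t$ is a diffeomorphism that
preserves $\Omega$ and the Poisson bracket, and
$\phi_t^{\pm1}-\mathrm{id}\in\Cb$.
\end{proposition}

For comparison, recall three facts about compactly supported Hamiltonian
flows on $\C^N$, all proved in \cite{HoZe1994}.
\begin{enumerate}
\item If $\phi_1(B_R)\subset \mathrm{Cyl}_r$, then $R\le r$ (Gromov).
\item A diffeomorphism that is a uniform limit of symplectic
diffeomorphisms is symplectic (Eliashberg, Gromov).
\item If $\phi_1(B_R)\cap B_R=\emptyset$, then $\sup|H|\ge cR^2$, where
$c>0$ does not depend on $N$ (Hofer).
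\end{enumerate}
None of these statements depends on $N$. We shall see that all three fail
on $\HH$.

\section{Motivation: Coupling Through a Momentum Map}\label{s:motivation}
This section is heuristic and is not used in the proofs.

Suppose that the unitary group of a Hilbert space $\KK$ acts canonically on
a phase space, which we call the reservoir. Let $J_\xi$ be the momentum
function of a self-adjoint operator $\xi$, so that the $J_\xi$ obey the
Lie-Poisson relations. Let $y$ be the state of a second system, and let
$G(t,y)$ be a family of unitary operators with $G(0,y)=I$. Couple the two
systems by the Hamiltonian
\[
H=J_{\Xi(t,y)},\qquad \Xi=-i(\partial_tG)G^*.
\]
If the momentum map is small, then $y$ hardly moves for $0\le t\le1$, while
the reservoir is turned by $G(t,y)$. To leading order, the total impulse
$\int_0^1D_vH\,dt$ that $y$ receives in a direction $v$ is $J_{A_v}$, where
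\[
A_v=-i(D_vG)G^*\big|_{t=1}.
\]
If $A_v$ were a scalar $\alpha(v)I$, the impulse would be a multiple of the
one-form $\alpha$. A one-form that is not closed drives a motion that is
not Hamiltonian, and repeating the cycle would make this motion visible.

Two things stand in the way. First, $A$ is a flat connection, so
$A=\alpha I$ forces $d\alpha=0$. We shall settle for
$A=n\alpha I+O(\sqrt n)$ with $n$ large. Even this is impossible when
$\dim\KK<\infty$, because the trace of $A$ is exact. In infinite dimensions
it can be arranged.

Second, the state of the reservoir is part of the initial condition, and we
cannot choose it. The momentum map must be small, with $J_I$ known, on a
whole large ball. This is not so for the linear action on $\KK$. We
therefore take as reservoir a one dimensional continuum whose particles
have an internal state in $\KK$, and we act only on its first $\delta$
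units of mass.

\section{A Lie-Poisson Reservoir}\label{s:reservoir}
Let $\KK$ be an infinite dimensional complex Hilbert space, with norm
$|\cdot|$. Let $\mathcal S$ be the space of bounded self-adjoint operators
on $\KK$, and put
\[
\WW=L^2([0,1];\KK).
\]

\paragraph{Lagrangian Labels.}
We regard $\frac12|w|^2$ as the mass density of $w\in\WW$. The particle at
$x$ then has the label
\[
m_w(x)=\frac12\int_0^x|w(x')|^2\,dx'.
\]
Let $\mathfrak g$ be the space of $\xi\in\Cb(\R,\mathcal S)$ such that
$\xi(\sigma)=0$ for $\sigma\ge1$. It is a Lie algebra under the pointwise
bracket $i[\xi_1,\xi_2]$. For $0<\delta\le\frac12$ and $\xi\in\mathfrak g$,
define
\begin{equation}\label{e:J}
J_\xi(w)=\frac12\int_0^1
\scal{w(x)}{\xi\big(m_w(x)/\delta\big)w(x)}dx .
\end{equation}
The change of variables $x\mapsto m_w(x)$ is only absolutely continuous and
need not be invertible. Nevertheless, as with the reduction map of
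\cite{VaMa2005}, the Lie-Poisson relations hold exactly on a suitable class
of functions.

\begin{proposition}\label{p:J}
The functions \textup{(\ref{e:J})} have the following properties.
\begin{enumerate}
\item[\rm(i)] If $\EE$ is a real Hilbert space and
$\Xi\in\Cb(\EE\times\R,\mathcal S)$ vanishes for $\sigma\ge1$, then
$(y,w)\mapsto J_{\Xi(y,\cdot)}(w)$ belongs to $\Cb(\EE\times\WW,\R)$.
\item[\rm(ii)] The gradient $\nabla J_\xi(w)$ vanishes on
$\{x: m_w(x)\ge\delta\}$, and
\[
|J_\xi|\le\delta\sup\|\xi\|,\qquad
\|\nabla J_\xi\|\le\sqrt{2\delta}\,\big(\sup\|\xi\|+\sup\|\xi'\|\big).
\]
\item[\rm(iii)] $\{J_{\xi_1},J_{\xi_2}\}=J_{i[\xi_1,\xi_2]}$. For each $x$,
the function $w\mapsto m_w(x)$ Poisson commutes with every $J_\xi$.
\item[\rm(iv)] If $\|w\|\ge1$ and $c\in\R$, then
\[
|J_\xi(w)-c\delta|\le\delta\int_0^1\|\xi(\sigma)-cI\|\,d\sigma .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
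Let $I_w=\{x: m_w(x)<\delta\}$. This is an initial segment of $[0,1]$, and
\begin{equation}\label{e:Iw}
\|w\|_{L^2(I_w)}\le\sqrt{2\delta}.
\end{equation}

The map $w\mapsto m_w$ is a continuous quadratic map into $C[0,1]$. The map
$(y,m)\mapsto\Xi(y,m(\cdot)/\delta)$ is smooth from $\EE\times C[0,1]$ to
$C([0,1],\mathcal S)$, by Taylor's formula with uniform remainder. Hence
the function in (i) is smooth. Each of its derivatives in unit directions
is a finite sum of integrals over $I_w$. Each integrand is a product of
derivatives of $m_w(x)$ with respect to $w$ and one factor
$\scal{w_1(x)}{T(x)w_2(x)}$. Here $T$ is a constant times a derivative of
$\Xi$, and each $w_j$ is either $w$ or one of the directions. For
$x\in I_w$, the first derivative of $m_w(x)$ has norm at most
$\sqrt{2\delta}$, the second has norm at most $1$, and the others vanish.
Together with (\ref{e:Iw}) this proves (i).

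Differentiating (\ref{e:J}) and changing the order of integration, we get
\begin{equation}\label{e:grad}
\nabla J_\xi(w)=\big(\xi(m_w/\delta)+\varphi_\xi\big)w,\qquad
\varphi_\xi(x)=\frac1{2\delta}\int_x^1\scal{w}{\xi'(m_w/\delta)w}dx'.
\end{equation}
The function $\varphi_\xi$ is real and vanishes outside $I_w$. By
(\ref{e:Iw}), $|\varphi_\xi|\le\sup\|\xi'\|$, and (ii) follows.

For $T_1,T_2\in\mathcal S$ and $k\in\KK$ we have
\[
(T_1k,iT_2k)=\tfrac12\scal{k}{i[T_1,T_2]k}.
\]
Apply this at each $x$ to the gradients (\ref{e:grad}). The scalars
$\varphi_{\xi_j}(x)$ drop out of the commutator, which gives the first part
of (iii). The second part follows in the same way, since the gradient of
$m_w(x)$ is $1_{[0,x]}w$.

Finally, $m_w$ pushes the measure $\frac12|w|^2dx$ forward to Lebesgue
measure on $[0,\frac12\|w\|^2]$. This interval contains $[0,\delta]$ when
$\|w\|\ge1$, and (iv) follows.
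\end{proof}

\paragraph{A Family of Unitary Operators.}
We next need a case of Kuiper's theorem with uniform bounds. Let $S$ be the
unit sphere of the complex space $\ell^2$.

\begin{proposition}\label{p:U}
There is a smooth map $U$ from $\R\times\ell^2$ to the bounded operators on
$\KK$, with every derivative bounded on bounded sets, such that for
$\zeta\in S$ the operator $U(\tau,\zeta)$ is unitary and
\[
U(0,\zeta)=I,\qquad U(1,e^{i\theta}\zeta)=e^{i\theta}U(1,\zeta)
\quad(\theta\in\R).
\]
\end{proposition}

\begin{proof}
Identify $\ell^2\otimes\ell^2$ unitarily with $\ell^2$. Then
$k\mapsto\zeta\otimes k$ becomes an operator $E(\zeta)$ on $\ell^2$. It is
complex linear in $\zeta$, and it is an isometry when $\zeta\in S$. Put
$\Pi(\zeta)=E(\zeta)E(\zeta)^*$. Fix isometries $S_1,S_2$ of $\ell^2$ with
$S_1S_1^*+S_2S_2^*=I$. On $\LL=\ell^2\otimes\ell^2$ define
\[
T_1(\zeta)=E(\zeta)\otimes S_1,\qquad
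T_2(\zeta)=\Pi(\zeta)\otimes S_2+(I-\Pi(\zeta))\otimes I .
\]
For $\zeta\in S$ the operator $\Pi(\zeta)$ is a projection, so
\[
T_1^*T_1=T_2^*T_2=I,\qquad T_1T_1^*+T_2T_2^*=I .
\]
In other words, $(k_1,k_2)\mapsto T_1k_1+T_2k_2$ is a unitary map
$\LL\oplus\LL\to\LL$. Therefore
\[
\Gamma(\zeta)=T_1(\zeta)T_2(\bar\zeta)^*+T_2(\zeta)T_1(\bar\zeta)^*
\]
is unitary on $\LL$ for $\zeta\in S$; here the bar is complex conjugation
in $\ell^2$. Since $T_1(e^{i\theta}\zeta)=e^{i\theta}T_1(\zeta)$ and
$T_2(e^{i\theta}\zeta)=T_2(\zeta)$, we have
$\Gamma(e^{i\theta}\zeta)=e^{i\theta}\Gamma(\zeta)$.

Now identify $\KK$ with $\LL\otimes\ell^2$. We join $\Gamma\otimes I$ to
the identity. For an orthogonal projection $Q$ on $\ell^2$, let
\[
\Gamma_Q=\Gamma\otimes Q+I\otimes(I-Q),
\]
which is unitary for $\zeta\in S$. Write $I=Q_1+Q_2+Q_3+Q_4$ with mutually
orthogonal projections of infinite rank. Checking on the range of each
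$I\otimes Q_j$, one finds
\[
\Gamma\otimes I=\Gamma_{Q_1+Q_2+Q_3}\;\Gamma_{Q_3}^*\;
\Gamma_{Q_1+Q_3+Q_4}\;\Gamma_{Q_1}^* .
\]
The four projections in the subscripts all have infinite rank and infinite
corank, so they are unitarily equivalent to $Q_1$. By the spectral theorem,
every unitary operator is $e^{iC}$ for some bounded self-adjoint $C$. Hence
there are paths $\Pi_j(\tau)=e^{i\tau C_j}Q_1e^{-i\tau C_j}$,
$j=1,\dots,4$, that reach these four projections at $\tau=1$. Set
\[
U(\tau,\cdot)=\Gamma_{\Pi_1(\tau)}\,\Gamma_{\Pi_2(\tau)}^*\,
\Gamma_{\Pi_3(\tau)}\,\Gamma_{\Pi_4(\tau)}^* .
\]
On $S$ this equals $I$ at $\tau=0$ and $\Gamma\otimes I$ at $\tau=1$. It is
a continuous polynomial in $\zeta$ and the $\Pi_j(\tau)$, which gives the
bounds.
\end{proof}

\paragraph{The Impulse of One Cycle.}
Let $\EE$ be a real Hilbert space, of finite or infinite dimension. Let
$a\in\Cb(\EE,\EE)$, and let $\beta\in\Cb(\EE,\R)$ have bounded support and
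equal $1$ wherever $a\ne0$. Below, $D_v$ is the derivative with respect to
$y\in\EE$ in the direction $v$, and $\Xi(t,y)$ stands for the element
$\Xi(t,y,\cdot)$ of $\mathfrak g$. The next theorem is the heart of the
construction.

\begin{theorem}\label{t:impulse}
There are constants $\kappa,C>0$ such that, for each integer $n\ge2$, there
is a map $\Xi\in\Cb(\R\times\EE\times\R,\mathcal S)$ with the following
properties.
\begin{enumerate}
\item[\rm(i)] $\Xi(t,y,\sigma)$ has period $1$ in $t$. It vanishes for $t$
within $\frac13$ of an integer, for $\sigma\ge1$, and where $\beta(y)=0$.
Moreover, $\|\Xi\|\le C$ and $\|D_v\Xi\|\le Cn\|v\|$.
\item[\rm(ii)] For each $\Lambda>0$ there is $\delta_0(n,\Lambda)>0$ such
that the following holds for $\delta\le\delta_0$. Let $y(t)\in\EE$ and
$w(t)\in\WW$, $0\le t\le1$, be $C^1$ curves with
\begin{equation}\label{e:hyp}
\|w\|\ge1,\qquad \|\dot y\|\le\Lambda\sqrt\delta,\qquad
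\|\dot w-i\nabla J_{\Xi(t,y)}(w)\|\le\Lambda\delta .
\end{equation}
Put $h=\kappa n\delta$. Then, for all $v\in\EE$,
\begin{equation}\label{e:impulse}
\left|\int_0^1J_{D_v\Xi(t,y(t))}(w(t))\,dt-h\,\big(a(y(1)),v\big)\right|
\le \frac{Ch}{\sqrt n}\,\|v\| .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Constants denoted by $C$ depend only on $a$ and $\beta$. We first represent
the one-form $(a,dy)$ by Clebsch variables (compare \cite{MaWe1983} and the
universal connections of \cite{NaRa1961}), and then take a tensor power.

\begin{lemma}\label{l:clebsch}
There is $\kappa>0$, and for each $n$ there is $\zeta_n\in\Cb(\EE,\ell^2)$
with values in $S$, such that $\zeta_n$ equals a constant $\zeta_n^0$ on
$\{\beta=0\}$ and
\[
\big\|D_v\zeta_n-i\kappa n\,(a,v)\,\zeta_n\big\|\le C\sqrt n\,\|v\| .
\]
\end{lemma}

\begin{proof}
Embed $\EE$ isometrically in the real sequences of $\ell^2$. Put
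$p=c\,a(y)$ and $q=c\,\beta(y)y$, with $c>0$ so small that
$\|p\|^2+\|q\|^2\le\frac12$ everywhere. The map
\[
\zeta=e^{i(p,q)}\Big(\sqrt{1-\|p\|^2-\|q\|^2}\ \oplus\ (p+iq)\Big)
\in\C\oplus\ell^2
\]
is of class $\Cb$, has unit length, and is constant on $\{\beta=0\}$. The
product $\scal{\zeta}{D_v\zeta}$ is purely imaginary, with imaginary part
\[
D_v(p,q)+(p,D_vq)-(q,D_vp)=2(p,D_vq)=2c^2(a,v).
\]
The last step uses $\beta=1$ on the open set $\{a\ne0\}$. Thus, with
$\kappa=2c^2$,
\[
D_v\zeta=i\kappa(a,v)\zeta+\rho,\qquad \scal{\zeta}{\rho}=0,\qquad
\|\rho\|\le C\|v\| .
\]
Let $\zeta_n=\zeta^{\otimes n}$, and identify
$(\C\oplus\ell^2)^{\otimes n}$ unitarily with $\ell^2$. Then
$D_v\zeta_n-i\kappa n(a,v)\zeta_n$ is the sum of the $n$ tensors
$\zeta\otimes\dots\otimes\rho\otimes\dots\otimes\zeta$. These are mutually
orthogonal, so their sum has norm $\sqrt n\,\|\rho\|$.
\end{proof}

Define the unitary operators
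\[
g(\tau,y)=U(\tau,\zeta_n(y))\,U(\tau,\zeta_n^0)^*,\qquad 0\le\tau\le1 .
\]
Then $g=I$ when $\tau=0$ or $\beta(y)=0$. The map $U$ does not depend on
$n$, so for unit vectors $v$,
\begin{equation}\label{e:gbounds}
\|\partial_\tau g\|\le C,\qquad
\|D_vg\|+\|D_v\partial_\tau g\|\le Cn .
\end{equation}
By Proposition \ref{p:U}, the derivative of $U(1,\cdot)$ at $\zeta\in S$ in
the direction $i\zeta$ is $iU(1,\zeta)$. Lemma \ref{l:clebsch} therefore
gives
\begin{equation}\label{e:gscalar}
\big\|D_vg(1,y)-i\kappa n\,(a(y),v)\,g(1,y)\big\|\le C\sqrt n .
\end{equation}

Choose smooth functions $\lambda,\chi:\R\to[0,1]$ as follows. The function
$\lambda$ does not depend on $n$, equals $0$ for $t\le\frac13$, and equals
$1$ for $t\ge\frac23$. The function $\chi$ equals $1$ for
$\sigma\le1-n^{-1/2}$ and $0$ for $\sigma\ge1$. For $0\le t\le1$ set
\[
G(t,y,\sigma)=g\big(\lambda(t)\chi(\sigma),y\big),\qquad
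\Xi=-i(\partial_tG)G^*,\qquad A_v=-i(D_vG)G^*,
\]
and extend $\Xi$ periodically in $t$. Both $\Xi$ and $A_v$ are self-adjoint
and vanish for $\sigma\ge1$. Statement (i) follows from the definitions and
(\ref{e:gbounds}).

For (ii), let $\|v\|=1$. Equality of the mixed derivatives of $G$ gives
\begin{equation}\label{e:flat}
D_v\Xi=\partial_tA_v+i[A_v,\Xi].
\end{equation}
Write $\dot w=i\nabla J_\Xi(w)+b$, so that $\|b\|\le\Lambda\delta$. Along
the curves,
\[
\frac d{dt}J_{A_v(t,y)}(w)
=J_{\partial_tA_v}+\{J_{A_v},J_\Xi\}
+J_{D_{\dot y}A_v}+(\nabla J_{A_v},b).
\]
By Proposition \ref{p:J}(iii) and (\ref{e:flat}), the first two terms add
up to $J_{D_v\Xi}$. By Proposition \ref{p:J}(ii) and (\ref{e:hyp}), the sum
of the last two is at most $C_n\Lambda\delta^{3/2}$ in absolute value,
where $C_n$ does not depend on $\delta$. Since $A_v=0$ at $t=0$, we obtain
\begin{equation}\label{e:integrated}
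\left|\int_0^1J_{D_v\Xi}\,dt-J_{A_v(1,y(1))}(w(1))\right|
\le C_n\Lambda\delta^{3/2}.
\end{equation}

Now consider $A_v(1,y,\sigma)-\kappa n(a(y),v)I$. For
$\sigma\le1-n^{-1/2}$ its norm is at most $C\sqrt n$, by
(\ref{e:gscalar}). On the remaining interval, of length $n^{-1/2}$, its
norm is at most $Cn$, by (\ref{e:gbounds}). Proposition \ref{p:J}(iv) gives
\[
\big|J_{A_v(1,y)}(w)-h\,(a(y),v)\big|\le C\delta\sqrt n
=\frac{Ch}{\kappa\sqrt n}.
\]
If $\delta_0$ is small enough, the right side of (\ref{e:integrated}) is at
most $h/\sqrt n$. This proves (\ref{e:impulse}).
\end{proof}

\section{Geometric Properties of Hamiltonian Flows}\label{s:geometry}
We can now prove the main result. Part of the space $\HH$ itself will serve
as the reservoir.

\begin{theorem}\label{t:main}
Let $V\in\Cb([0,1]\times\HH,\HH)$ be a time dependent vector field with
bounded support, and let $\psi_t$ be its flow. For every $\eps>0$ there is
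$H\in\Cb([0,1]\times\HH,\R)$, with $|H|\le\eps$, whose Hamiltonian flow
$\phi_t$ satisfies
\[
\|\phi_t(z)-\psi_t(z)\|\le\eps
\qquad\text{for all } z\in\HH \text{ and } t\in[0,1].
\]
Moreover, let $\beta\in\Cb(\HH,\R)$ have bounded support, with $\beta(z)=1$
whenever $V(t,z)\ne0$ for some $t$. Then $H$ can be chosen to vanish where
$\beta$ does, and for $t$ near $0$ and $1$.
\end{theorem}

\begin{proof}
A suitable function of $\|z\|^2$ always provides such a $\beta$, so we fix
one. We begin with a special case.

\begin{lemma}\label{l:half}
The theorem holds if $V$ is independent of $t$ and takes its values in a
closed complex subspace $\HH_1$ of infinite codimension.
\end{lemma}

\begin{proof}
Identify $\HH_1^\perp$ unitarily with $\WW$, and let $P_1,P_2$ be the
orthogonal projections onto $\HH_1$ and $\WW$. Choose $R$ so that $\beta=0$
outside $B_R$. Fix $w_*\in\WW$ with $\|w_*\|=R+2$ and put $w=P_2z-w_*$.
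Then
\begin{equation}\label{e:wsize}
2\le\|w\|\le2R+2\qquad\text{for } z\in B_R .
\end{equation}

Apply Theorem \ref{t:impulse} with $\EE=\HH$, viewed as a real space, and
$a=-iV$. Consider the Hamiltonian
\[
K(t,z)=J_{\Xi(t,z)}(w).
\]
It is of class $\Cb$ by Proposition \ref{p:J}(i), and it vanishes where
$\beta$ does. It depends on $z$ in two ways, and accordingly $X_K=Y+Z$,
where
\[
Y=i\nabla J_\xi(w)\big|_{\xi=\Xi(t,z)}\in\WW,\qquad
(Z,iv)=J_{D_v\Xi(t,z)}(w)\quad\text{for all }v\in\HH .
\]
By Proposition \ref{p:J}(ii) there is a number $\Lambda$, depending on $n$
but not on $\delta$, such that
\begin{equation}\label{e:YZ}
\|Y+Z\|\le\Lambda\sqrt\delta,\qquad \|Z\|\le\Lambda\delta .
\end{equation}

Let $n$ be large and write $\eta=n^{-1/2}$. Put $\delta=1/(\kappa nk)$, so
that $h=1/k$, and take the integer $k$ so large that
\begin{equation}\label{e:choice}
\delta\le\min(\delta_0(n,\Lambda),\eta),\qquad h\le\eta,\qquad
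\Lambda\sqrt\delta\le\eta,\qquad \Lambda^2\delta^{3/2}\le\eta h .
\end{equation}
The Hamiltonian we want is
\[
H(t,z)=kK(kt,z).
\]
It satisfies $|H|\le Ck\delta=C/(\kappa n)$. In the rest of the proof,
constants do not depend on $n$, $k$ or the initial condition.

Points outside $B_R$ are fixed by both flows. Let $z(t)$, $0\le t\le k$, be
a trajectory of $X_K$ that starts in $B_R$, and hence stays there. By
(\ref{e:wsize}) and (\ref{e:YZ}), the hypotheses (\ref{e:hyp}) hold with
$y=z$ on each interval $[j-1,j]$. Since $(a,v)=(V,iv)$, the estimate
(\ref{e:impulse}) says that
\begin{equation}\label{e:cycle}
\left\|\int_{j-1}^jZ\,dt-hV(z(j))\right\|\le C\eta h,\qquad j=1,\dots,k .
\end{equation}
Since $P_1Y=0$ and $P_1V=V$, summation gives
\begin{equation}\label{e:P1}
\Big\|P_1\big(z(j)-z(0)\big)-h\sum_{l=1}^jV(z(l))\Big\|\le C\eta .
\end{equation}

It remains to show that $w$ hardly moves. The integral of $\|Y\|$ over
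$[0,k]$ need not be small. What saves us is that $Y$ always acts on nearly
the same particles. Indeed, by Proposition \ref{p:J}(iii), $Y$ does not
change the labels, so
\[
\frac d{dt}m_{w(t)}(x)=\big(1_{[0,x]}w(t),P_2Z\big).
\]
Integrate this over $[j-1,j]$. Replacing $w(t)$ by $w(j)$ causes an error
of at most $\Lambda^2\delta^{3/2}\le\eta h$. As $P_2V=0$, (\ref{e:cycle})
gives
\begin{equation}\label{e:P2Z}
\left\|\int_{j-1}^jP_2Z\,dt\right\|\le C\eta h .
\end{equation}
Thus, by (\ref{e:wsize}), $m_w(x)$ changes by at most $C\eta h$ over a full
cycle. Over part of a cycle it changes by at most
$(2R+2)\Lambda\delta\le C\eta$. Hence there is a constant $C_1$ such that
\[
|m_{w(t)}(x)-m_{w(0)}(x)|\le C_1\eta
\qquad\text{for all } x\in[0,1],\ t\in[0,k].
\]

Since $m_{w(0)}(1)\ge2$, for large $n$ there is a point $x_*$ with
$m_{w(0)}(x_*)=(C_1+1)\eta$. Then
\[
\delta\le\eta\le m_{w(t)}(x_*)\le(2C_1+1)\eta\qquad\text{for all }t\in[0,k].
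\]
By the upper bound, $w(j)$ and $w(0)$ both have norm at most $C\sqrt\eta$
on $[0,x_*]$. By the lower bound and Proposition \ref{p:J}(ii), $Y$
vanishes on $[x_*,1]$ at all times. On that interval, therefore,
$w(j)-w(0)=\int_0^jP_2Z\,dt$, which has norm at most $C\eta$ by
(\ref{e:P2Z}). Altogether,
\begin{equation}\label{e:P2}
\big\|P_2\big(z(j)-z(0)\big)\big\|\le C\sqrt\eta .
\end{equation}

The curve $\tilde z(t)=z(kt)$ is the trajectory of $X_H$. Within one cycle
it moves by at most $\Lambda\sqrt\delta\le\eta$. Hence (\ref{e:P1}) and
(\ref{e:P2}) give
\[
\left\|\tilde z(t)-\tilde z(0)-\int_0^tV(\tilde z(t'))\,dt'\right\|
\le C\sqrt\eta,\qquad 0\le t\le1 .
\]
By Gronwall's inequality, $\|\tilde z(t)-\psi_t(z(0))\|\le Cn^{-1/4}$. The
lemma follows on taking $n$ large.
\end{proof}

For general $V$, split $\HH$ into two orthogonal complex subspaces of
infinite dimension, with projections $P_1$ and $P_2$. Let $t_j=j/N$. Define
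$V^N$ to be $2P_1V(t_j,\cdot)$ on the first half of $[t_j,t_{j+1}]$ and
$2P_2V(t_j,\cdot)$ on the second half. Over $[t_j,t_{j+1}]$, the flows of
$V$ and $V^N$ both send $z$ to $z+N^{-1}V(t_j,z)+O(N^{-2})$, uniformly in
$z$. So the two flows differ by $O(N^{-1})$ on $[0,1]\times\HH$. Fix $N$ so
that they differ by at most $\eps/2$.

After rescaling time, each of the $2N$ stages of the flow of $V^N$ is the
flow on $[0,1]$ of a field $N^{-1}P_lV(t_j,\cdot)$. Apply Lemma
\ref{l:half} to each of these fields, with the same $\beta$ and with
tolerance $\eps'$. The resulting Hamiltonians vanish near the ends of their
time intervals, so they fit together smoothly into one Hamiltonian $H$, and
$|H|\le2N\eps'$. If $L$ is a Lipschitz constant for $V$ in $z$, the flow of
$H$ differs from that of $V^N$ by at most $2Ne^{2L}\eps'$. It remains to
choose $\eps'$ small.
\end{proof}

\paragraph{Squeezing.}
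Applying the theorem to a radial vector field settles the nonsqueezing
question.

\begin{theorem}\label{t:squeeze}
Let $0\le r_0<r<R<R_1$. There is $H\in\Cb([0,1]\times\HH,\R)$, vanishing
unless $r_0<\|z\|<R_1$, whose time one map satisfies
\[
\phi_1(B_R)\subset B_r\subset\mathrm{Cyl}_r .
\]
\end{theorem}

\begin{proof}
Pick $r'\in(r_0,r)$. Let $f,\tilde f\ge0$ be smooth functions with compact
support in $(r_0^2,R_1^2)$, such that $f=1$ on $[r'^2,R^2]$ and
$\tilde f=1$ on the support of $f$. The time one map of
\[
V(z)=-\log(R/r')\,f(\|z\|^2)\,z
\]
sends $B_R$ into the closure of $B_{r'}$. Apply Theorem \ref{t:main} with
$\beta=\tilde f(\|z\|^2)$ and $\eps<r-r'$.
\end{proof}

Write $\mathrm{Ham}(\HH)$ for the set of time one maps of Hamiltonians of
class $\Cb$ with bounded support.

\begin{corollary}\label{c:all}
The following hold on $\HH$.
\begin{enumerate}
\item[\rm(i)] There are diffeomorphisms that are not symplectic but are
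uniform limits of elements of $\mathrm{Ham}(\HH)$.
\item[\rm(ii)] For every $\eps>0$, any bounded set is moved off itself by
the time one map of some Hamiltonian of class $\Cb$ with $|H|\le\eps$.
\item[\rm(iii)] Let $\mathsf c$ be a function on bounded open sets, with
values in $[0,\infty]$, that is monotone under inclusion, is invariant
under $\mathrm{Ham}(\HH)$, and satisfies
$\mathsf c(B_R)=R^2\mathsf c(B_1)$. Then $\mathsf c(B_1)$ is $0$ or
$\infty$.
\item[\rm(iv)] There is a symplectic diffeomorphism of $B_1$ onto $\HH$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), apply Theorem \ref{t:main} to the radial field above. For (ii),
apply it to a field that equals a large constant vector on a large ball.
For (iii), Theorem \ref{t:squeeze} gives
$4\mathsf c(B_1)=\mathsf c(B_2)\le\mathsf c(B_1)$.

For (iv), let $r_j=1-2^{-j}$ and $F_1=\mathrm{id}$. Suppose that $F_j$ is a
symplectic diffeomorphism of $\HH$ at bounded distance from the identity.
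Then $F_j^{-1}(B_j)$ is bounded. By Theorem \ref{t:squeeze}, some
$\Phi_j\in\mathrm{Ham}(\HH)$ maps this set into $B_{r_{j+1}}$ and is the
identity on $B_{r_j}$. Put $F_{j+1}=F_j\circ\Phi_j^{-1}$. Then
\[
F_{j+1}=F_j\ \text{ on } B_{r_j},\qquad F_{j+1}(B_{r_{j+1}})\supset B_j .
\]
The map $B_1\to\HH$ that equals $F_j$ on each $B_{r_j}$ is therefore well
defined and bijective, and it is locally a symplectic diffeomorphism.
\end{proof}

Neither the time dependence nor the cutoff functions are responsible for
the failure of Gromov's theorem.

\begin{proposition}\label{p:poly}
For $0<r<R$ there is a continuous polynomial $P:\HH\to\R$ such that every
solution of $\dot z=X_P(z)$ with $z(0)\in B_R$ exists on $[0,1]$ and has
$z(1)\in\mathrm{Cyl}_r$.
\end{proposition}

\begin{proof}
Write $\HH=\C\oplus\HH'$ with $e\in\HH'$, and $z=(q+ip,z')$. Let $H$ be the
Hamiltonian on $\HH'$, constructed as in Theorem \ref{t:squeeze}, that
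sends the ball of radius $R$ into the ball of radius $r/2$. Extend it by
zero to all $t\in\R$, and put
\[
K(z)=H(q-R,z')-p .
\]
Hamilton's equations for $K$ give $\dot q=1$ and $\dot z'=X_H(q-R,z')$. So
by time $T=2R+1$, every trajectory that starts in $B_R$ has reached
$\mathrm{Cyl}_{r/2}$. The field $X_K$ is bounded and Lipschitz. By
Gronwall's inequality, it is enough to find a polynomial $P_0$ with
$\nabla P_0$ uniformly close to $\nabla K$ on a given ball, and to take
$P=TP_0$.

Consider the maps between Banach spaces that are limits of continuous
polynomials, uniformly on bounded sets together with their first
derivatives. This class is closed under composition and under forming
pairs. By the Weierstrass theorem, it contains every smooth Banach space
valued function $f$ of one real variable, and also the operator
$m\mapsto f\circ m$ on $C[0,1]$. When $V$ and $\beta$ are as in Theorem
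\ref{t:squeeze}, our formulas build $K$ in finitely many steps from such
maps and continuous polynomials. (In Lemma \ref{l:clebsch}, extend the
function $\sqrt{1-x}$ smoothly from $[0,\frac12]$ to $\R$.) Hence $K$
belongs to the class.
\end{proof}

\paragraph{Remark.}
Let $L$ be any self-adjoint operator on $\HH$, for instance the Laplacian
on $L^2$, and let $\nu>0$. Apply Theorem \ref{t:main} to a field equal to
$-\nu z$ on $B_R$, and put $\tilde H(t,z)=H(t,e^{-itL}z)$. The mild
solutions of the semilinear Hamiltonian equation
$\dot z=iLz+X_{\tilde H}(t,z)$ are $e^{itL}\phi_t(z_0)$. For all
$z_0\in B_R$ and $t\in[0,1]$, they lie within $\eps$ of the solutions of
the damped equation $\dot z=iLz-\nu z$. So the compactness hypothesis of
\cite{Kuksin1995} cannot be replaced by smoothness of the nonlinearity
in $z$.

\paragraph{An Ideal Fluid Coupled to the Reservoir.}
We return to the Lie-Poisson phase space of \cite{VaMa2005}. Let $M$ be a
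compact Riemannian manifold without boundary, and let
$s>\frac12\dim M+1$ be an integer. Let $\mathfrak X^s_{\rm div}$ be the
space of divergence free $H^s$ vector fields, with norm $\|\cdot\|_s$, and
let $P_e$ be the Hodge projection onto it. Fix smooth divergence free
fields $e_1,\dots,e_d$, and put
\[
y_l(u)=\scal{u}{e_l}_{L^2},\qquad
L_lu=P_e\big(\nabla_{e_l}u+(\nabla e_l)^Tu\big).
\]
Choose the sign of the Lie-Poisson bracket so that the kinetic energy
generates the Euler equations. Then the Hamiltonian vector field of $y_l$
is $-L_lu$. Consider the equation
\begin{equation}\label{e:fluid}
\partial_tu+P_e\nabla_uu+\sum_lc_lL_lu=0 .
\end{equation}
Whatever the coefficients $c_l(t)$ are, it conserves the circulation around
loops carried by $u+\sum c_le_l$.

We compare two choices of $c$. The first is a feedback law $c=a(y(u))$,
where $a:\R^d\to\R^d$ is smooth, has compact support, and need not be a
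gradient. (Modifications of the advecting velocity were used by
\cite{VaCaYo1989} to relax a flow while keeping its Casimirs.) The second
is
\begin{equation}\label{e:coupled}
c=\nabla_yH(t,y(u),w),\qquad \dot w=i\nabla_wH(t,y(u),w).
\end{equation}
Equations (\ref{e:fluid}) and (\ref{e:coupled}) are Hamilton's equations on
$\mathfrak X^s_{\rm div}\times\WW$, with the product bracket, for the
Hamiltonian $\frac12\|u\|_{L^2}^2+H(t,y(u),w)$.

\begin{theorem}\label{t:fluid}
Given $a$ and $N,\eps>0$, there is
$H\in\Cb([0,1]\times\R^d\times\WW,\R)$, with $|H|\le\eps$, such that the
following holds. Let $\bar u\in C([0,1],\mathfrak X^{s+2}_{\rm div})$ be
any solution of \textup{(\ref{e:fluid})} with $c=a(y(\bar u))$ and
$\|\bar u\|_{s+2}\le N$. Let $w_0\in\WW$ be any state with $\|w_0\|\ge1$.
Then the solution of \textup{(\ref{e:fluid})}, \textup{(\ref{e:coupled})}
with initial condition $(\bar u(0),w_0)$ exists on $[0,1]$ and satisfies
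\[
\|u(t)-\bar u(t)\|_s+\|w(t)-w_0\|\le\eps .
\]
\end{theorem}

\begin{proof}
Apply Theorem \ref{t:impulse} with $\EE=\R^d$. As before, set
$\eta=n^{-1/2}$, $\delta=1/(\kappa nk)$ and $H=kJ_{\Xi(kt,y)}(w)$, with $k$
large in terms of $n$ and $N$. Constants below do not depend on $n$, $k$,
$\bar u$ or $w_0$. By Theorem \ref{t:impulse}(i),
\[
|H|\le C/n,\qquad |c|\le Ckn\delta\le C .
\]
The labels $m_w(x)$ are now conserved exactly. So $\|w\|$ is constant, and
$w$ changes only on the fixed interval $\{m_{w_0}<\delta\}$. In particular,
$\|w(t)-w_0\|\le2\sqrt{2\delta}$.

The terms added to the Euler equations are transport by fixed smooth
fields, with bounded coefficients that are Lipschitz in
$(u,w)\in L^2\times\WW$. The usual energy method (see \cite{Taylor2011},
Chapter 17) therefore gives a unique solution in $H^{s+2}$, which continues
as long as $\|u\|_s$ stays bounded. The method rests on the commutator
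estimate
\begin{equation}\label{e:comm}
|(P_e\nabla_uf,f)_s|\le C\|u\|_s\|f\|_s^2
\end{equation}
for divergence free $u$ and $f$, where the $H^s$ product is defined by the
Hodge Laplacian.

We work on the maximal time interval on which $\|u\|_s\le N+1$. There
$|\frac d{dt}y(u)|\le C$. In the time variable $kt$, the speed of $y$ is at
most $C/k=C\kappa n\delta\le\sqrt\delta$. So (\ref{e:hyp}) holds with
$\Lambda=1$. Summing (\ref{e:impulse}) over the cycles, we find that
\[
b(t)=\int_0^t\big(c-a(y(u))\big)\,dt'
\qquad\text{satisfies}\qquad |b(t)|\le C(\eta+k^{-1})\le C\eta .
\]
Put $\rho=\sum b_lL_l\bar u$ and $f=u-\bar u+\rho$. Then
$\|\rho\|_{s+1}\le C\eta$, $f(0)=0$, and
\begin{align*}
\partial_tf={}&-P_e\nabla_u(f-\rho)-P_e\nabla_{f-\rho}\bar u
-\sum_lc_lL_l(f-\rho)\\
&+\sum_l\big(a_l(y(\bar u))-a_l(y(u))\big)L_l\bar u
+\sum_lb_lL_l\partial_t\bar u .
\end{align*}
Since $\|\partial_t\bar u\|_{s+1}\le C$, the estimate (\ref{e:comm}) gives
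\[
\frac d{dt}\|f\|_s^2\le C\big(\|f\|_s^2+\eta^2\big).
\]
Hence $\|u-\bar u\|_s\le C\eta$. For large $n$ this shows that the interval
is all of $[0,1]$, and the theorem follows.
\end{proof}

\section{Conclusions}\label{s:conclusions}
We have shown that, on an infinite dimensional Hilbert space, the fact that
a flow is canonical places no restriction on it that is stable under
uniform approximation. This holds for a strong symplectic form and for
vector fields with bounded derivatives. The source of the phenomenon is
Proposition \ref{p:U}, which has no finite dimensional counterpart.
Lagrangian labels allow it to be used on an arbitrarily small amount of
mass, uniformly over all states.

A nonsqueezing theorem for a PDE must therefore use more about the equation
than its Hamiltonian form and the smoothness of its flow. The known
theorems do so through compactness or finite dimensional approximation.
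Theorem \ref{t:squeeze} also shows that the convexity hypothesis of
\cite{AbMa2015} cannot be dropped, and Corollary \ref{c:all}(iii) shows
that their capacity for convex sets does not extend to a capacity on all
bounded open sets.

Our Hamiltonians are nonlocal and were designed for the purpose. We do not
claim that the Euler flow itself, or any of the classical wave equations,
squeezes a ball. The following questions remain.
\begin{enumerate}
\item Is there a local Hamiltonian PDE with finitely many components, well
posed in its symplectic Hilbert space, that violates nonsqueezing?
\item In Theorem \ref{t:fluid} the reservoir is external to the fluid. Can
a small parcel of the fluid play this role, as part of $\HH$ does in
Theorem \ref{t:main}?
\item By Corollary \ref{c:all}(iv), a ball and the whole space are
symplectomorphic. Is a strong symplectic Hilbert manifold determined by its
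homotopy type together with the cohomology class of its form?
\end{enumerate}

\end{document}
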